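\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3.3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{qtn}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Lagrangian tubes and embeddings of polydiscs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that symplectic embeddings of four-dimensional polydiscs are governed by an integer count of discs rather than by volume. For an integer $n\geq 2$ and a real number $d\geq n$, the polydisc $P(1,b)$ embeds into every neighbourhood of $P(n,d)$ if and only if $b\leq n(d-1)$. For all other polydisc targets, and for the ball, we find the maximal $b$ up to an error of lower order. It follows that a polydisc never fills a ball or a different polydisc. The obstruction is carried by a set of measure zero, a one-parameter configuration of Lagrangian tori with one disc attached. The proof follows a connected family of holomorphic curves of high genus through moving point constraints.
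\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Overview}
Symplectic embeddings preserve volume. Since Gromov's non-squeezing theorem \cite{Gr}, a basic problem has been to find out what else they must respect. In dimension four there is a complete criterion when the source is an ellipsoid and the target is a ball or a polydisc \cite{MS,CFS,CG}. Much less is known when the source is itself a polydisc. Symplectic folding \cite{LM1,Sch} produces efficient embeddings of long polydiscs, and Guth \cite{Guth} decided, up to a constant factor, when one polydisc embeds into another. To our knowledge, sharp obstructions have been found only when the source is short or the target is too narrow for folding to help.

The paper contains three results. First, we solve the embedding problem for two four-dimensional polydiscs whenever the smaller area of the target is an integer multiple of the smaller area of the source. In the remaining cases we solve it up to an error which does not depend on the length of the target. The leading term involves the integer part of the ratio of the two smaller areas.

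Second, we show that when a long polydisc is embedded into a ball, the capacity of the ball must exceed the volume bound by a definite amount. This amount lies between $1/2$ and $3/2$ times the smaller area of the polydisc.

Third, we show that all these obstructions persist when the polydisc is replaced by a subset of measure zero.

Our starting point is a result of Polterovich and Shelukhin \cite{PS} in Hofer's geometry. Let $K$ be a circle on the sphere of area $1$ which bounds a disc of area $r\in(1/(k+1),1/k)$. They showed that the flow of a suitably normalized bump function $H$ along $K$ has asymptotic Hofer norm $1/k$; see also \cite{CGHMSS}. Here $k$ is the number of disjoint copies of the disc that fit into the sphere. By the gluing construction of Lalonde and McDuff \cite{LM2}, a short Hamiltonian path to the time-$t$ map gives an embedding of the region under the graph of $tH$ into a short product of surfaces. Such embeddings are very special, as they respect a fibration by spheres. We ask whether the integer $k$ remains visible to \emph{arbitrary} symplectic embeddings, which may fold the region in any way. The answer is yes, and in the form given below it includes the sharp lower order term.

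The mechanism is simple. After a suitable stretching, a holomorphic curve meets $P(1,b)$ in vertical discs of area $1$ and horizontal sheets of area $b$. A curve through $m$ points of the polydisc needs either $m$ discs or a sheet, and a capacity records only the cheaper option. However, a \emph{connected family} of curves which passes from the first option to the second must contain a curve which pays for both. We construct such a family by starting from a union of spheres and releasing its components one at a time.

\subsection{Polydiscs in polydiscs}
Let $D(a)\subset\C$ be the closed disc of area $a$ centred at the origin. Put
\[
P(a,b)=D(a)\times D(b),\qquad B(R)=\{\pi|z|^2+\pi|w|^2\leq R\}\subset\C^2 .
\]
An \emph{embedding} of a compact set always means a symplectic embedding of a neighbourhood of it. We write $\lambda X$ for the dilation of $X$ which multiplies areas by $\lambda$. A set \emph{almost embeds} into $X$ if it embeds into $\lambda X$ for every $\lambda>1$. Define
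\[
\beta(X)=\sup\{b\;:\;P(1,b)\text{ almost embeds into }X\}.
\]
By scaling, $P(1,b)$ almost embeds into $X$ if and only if $b\leq\beta(X)$.

\begin{thm}\label{thm:poly}
Let $2\leq c\leq d$ and $n=\lfloor c\rfloor$. Then
\[
n(d-1)\;\leq\;\beta(P(c,d))\;\leq\; n(d-1)+n(c-n).
\]
In particular, for every integer $n\geq2$ and every real $d\geq n$,
\[
\beta(P(n,d))=n(d-1).
\]
\end{thm}

For $1\leq c<2$ one has $\beta(P(c,d))=d$. Results in this narrow range, and for short sources, are due to Hutchings \cite{Hu} and Hind--Opshtein \cite{HO}; our argument covers the narrow range as well. The lower bound in Theorem \ref{thm:poly} comes from a variant of multiple folding. The construction of Schlenk \cite{Sch} loses length $2$ at each of its $n-1$ folds. Ours performs all the folds at once and loses $n$ in total, and the theorem shows that this is optimal.

Theorem \ref{thm:poly} gives, for every $c\geq1$,
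\[
\lim_{d\to\infty}\frac{\beta(P(c,d))}{cd}=\frac{\lfloor c\rfloor}{c}.
\]
Thus a long polydisc fills the same proportion of a long target as disjoint discs of area $1$ fill of the disc $D(c)$. Ellipsoids behave differently: for $c>1$ and large integer $d/c$, the ellipsoid with smaller area $1$ and the right volume fills $P(c,d)$ completely \cite{CFS}.

\subsection{Polydiscs in the ball}
For the ball the integer count takes the form of a Riemann sum. Put
\[
\Sigma(R)=\sum_{i=1}^{\lfloor R\rfloor}(R-i).
\]
This is the total length of the slices of the moment triangle of $B(R)$ at positive integer heights. Sums over equally spaced circles of this kind appear in the Lagrangian control property of the estimators of \cite{PS}.

\begin{thm}\label{thm:ball}
For $R\geq7/2$,
\[
\Sigma(R)-R+2\;\leq\;\beta(B(R))\;\leq\;\Sigma(R)-1 .
\]
Consequently, for $b\geq7/2$ the infimum $\rho(b)$ of those $R$ for which $P(1,b)$ embeds into $B(R)$ satisfies
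\[
\sqrt{2b}+\tfrac12\;<\;\rho(b)\;<\;\sqrt{2b}+\tfrac32 .
\]
\end{thm}

The volume bound is $\rho(b)\geq\sqrt{2b}$. The value $\rho(2)=3$ was found by Hind and Lisi \cite{HL}. The work of Hutchings \cite{Hu} and Christianson--Nelson \cite{CN} determines $\rho(b)$ for $1\leq b\leq(5+\sqrt7)/3$, and \cite{Hu} contains further lower bounds for $b\leq 8$. ECH capacities do not detect Theorem \ref{thm:ball}. Indeed, for integer $b$ they coincide with those of the ellipsoid $E(1,2b)$ (compare \cite{CFS}), which fills a ball once $b\geq5$ \cite{MS}.

Floer, Hofer and Wysocki \cite{FHW} classified open polydiscs up to symplectomorphism. In dimension four we obtain a stronger statement.

\begin{cor}[No full fillings]\label{cor:fill}
Suppose that a polydisc $P\subset\C^2$ almost embeds into a polydisc or a ball $X$ of the same volume. Then $X$ is a polydisc with the same two areas as $P$.
\end{cor}

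\subsection{Lagrangian tubes}
The side $\partial D(1)\times D(b)$ of the polydisc is a one-parameter configuration of disjoint Lagrangian tori $\partial D(1)\times\partial D(s)$, completed by a central circle. By a theorem of Hind and Opshtein \cite{HO}, each of these tori can be moved by a Hamiltonian diffeomorphism into any ball of capacity greater than $3$, however large $s$ is. The configuration as a whole is far more rigid. Define the \emph{tube}
\[
\bT(b)=\big(\partial D(1)\times D(b)\big)\cup\big(D(1)\times\{0\}\big)\subset P(1,b).
\]
It has measure zero.

\begin{thm}[Rigidity of tubes]\label{thm:tube}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Let $1\leq c\leq d$ and $n=\lfloor c\rfloor$. If $\bT(b)$ embeds into $\Int P(c,d)$, then
\[
b\leq\max\{d,\;n(c+d-n-1)\}.
\]
\item If $\bT(b)$ embeds into $\Int B(R)$, then $b\leq\max\{R,\;\Sigma(R)-1\}$.
\end{enumerate}
\end{thm}

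All the obstructions stated above follow from Theorem \ref{thm:tube}. In particular, a tube almost embeds into $P(n,d)$, where $n\geq2$ is an integer and $d\geq n$, exactly when the solid polydisc does.

Two things are left open. For non-integer $c\geq 2$, and for the ball, we do not find the exact value of $\beta$. Also, the method needs a continuous configuration of tori, and it does not decide whether a single small torus has finite packing number in the four-ball.

\medskip\noindent
{\sc Organization of the paper:} Section \ref{sec:tools} states the two tools of the paper, sheet counters and a continuation theorem. In Section \ref{sec:obstr} we use them to prove Theorem \ref{thm:tube}. Section \ref{sec:fold} contains the folding construction and completes the proofs of Theorems \ref{thm:poly} and \ref{thm:ball} and of Corollary \ref{cor:fill}. The two tools are established in Section \ref{sec:constr}. Section \ref{sec:further} lists open questions.

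\section{Sheet counters}\label{sec:tools}

Throughout, $(M,\om)$ is either $\C P^2$ with lines of area $R$, or the product $S^2(c)\times S^2(d)$ of spheres of areas $c$ and $d$. Let $\Delta\subset M$ be the line at infinity in the first case, and the union of the two spheres at infinity in the second. Then $M\setminus\Delta$ is symplectomorphic to $\Int B(R)$ or to $\Int P(c,d)$, respectively. The homology classes of the components of $\Delta$ are called \emph{basic}. For $A\in H_2(M;\Z)$ put
\[
\delta(A)=\tfrac12\big(A\cdot A+c_1(A)\big).
\]
Then $\delta(A+B)=\delta(A)+\delta(B)+A\cdot B$. A basic class $Z$ has $\delta(Z)=Z\cdot Z+1$, and therefore
\begin{equation}\label{eq:jump}
\delta(A)-\delta(A-Z)=A\cdot Z+1 .
\end{equation}

Let $J$ be an $\om$-compatible almost complex structure. A \emph{$J$-cycle} is a finite sum, possibly empty, of closed irreducible $J$-holomorphic curves with positive integer coefficients. We denote by $\cC_A(J)$ the space of $J$-cycles in the class $A$, with the weak topology of currents. We call $J$ \emph{admissible} if the components of $\Delta$ are $J$-holomorphic. We use two classical facts, for which see \cite{Gr} and \cite[Chapters 2, 7 and 9]{MSa}.
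\begin{itemize}
\item (Positivity of intersections) Distinct irreducible $J$-curves meet in finitely many points. If $C\in\cC_A(J)$ contains more than $A\cdot[S]$ points of an irreducible $J$-curve $S$ with $[S]\cdot[S]\geq 0$, then $S$ is a component of $C$.
\item (Spheres) Let $J$ be admissible and $Z$ basic. Any $\delta(Z)$ distinct points lie on an embedded $J$-sphere in the class $Z$. These spheres form a connected subset of $\cC_Z(J)$, which contains the corresponding component of $\Delta$.
\end{itemize}

The first tool is a continuous function on cycles which counts their horizontal sheets along the tube.

\begin{thm}[Sheet counters]\label{thm:counter}
Suppose that $\bT(b)$ is embedded in $M\setminus\Delta$. For every sufficiently small $\eps>0$ there exist
\begin{itemize}
\item admissible almost complex structures $J_T$, $T\geq1$,
\item pairwise disjoint non-empty open sets $O_1,O_2,\ldots\subset M$,
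\item a smooth two-form $\Theta$ supported in $M\setminus\Delta$,
\end{itemize}
such that the function $h(C)=\int_C\Theta$ has the properties below. In the last two, $T_\nu\to\infty$, the cycles $C_\nu\in\cC_A(J_{T_\nu})$ lie in a fixed class $A$, they all meet the same $m\geq0$ of the sets $O_a$, and $h(C_\nu)\to\eta$.
\begin{enumerate}[label=\arabic*.]
\item (Positivity) $h\geq0$ on $J_T$-cycles.
\item (Discs) If $\eta<1$, then $\om(A)\geq(1-\eps)m$.
\item (Barrier) If $0<\eta<1$, then $\om(A)\geq b+(1-\eps)m$.
\end{enumerate}
\end{thm}

Clearly $h$ is additive and continuous, and it vanishes on the components of $\Delta$.

\begin{lma}\label{lma:spheres}
Let $Z$ be a basic class with $\om(Z)<b$. Then the supremum of $h$ over the embedded $J_T$-spheres in the class $Z$ tends to $0$ as $T\to\infty$.
\end{lma}

\begin{proof}
Otherwise the supremum exceeds some $\eta\in(0,1)$ along a sequence $T_\nu\to\infty$. The family of spheres is connected and contains a sphere with $h=0$, so it contains one with $h=\eta$. The barrier property with $m=0$ gives $\om(Z)\geq b$.
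\end{proof}

The second tool is a standard consequence of the non-vanishing of Gromov invariants. It requires no genericity.

\begin{thm}[Continuation]\label{thm:cont}
Let $J$ be a compatible almost complex structure, and let $A$ be a sum of basic classes with $A\cdot A>0$. Let $p_a:[0,N]\to M$, $1\leq a\leq\delta(A)$, be continuous paths. Then there is a compact connected set $\cK\subset[0,N]\times\cC_A(J)$, containing points with $t=0$ and with $t=N$, such that for every $(t,C)\in\cK$ the cycle $C$ passes through all the points $p_a(t)$.
\end{thm}

Both theorems are proved in Section \ref{sec:constr}.

\section{Embedding obstructions: proofs}\label{sec:obstr}

\subsection{The key inequality}
The proof below forces components onto a curve by placing point constraints on a sphere. This device is familiar from enumerative geometry, for instance from the work of Caporaso and Harris \cite{CH}. Energy barriers of polydiscs have been used before to obstruct isotopies of embeddings \cite{FHW,GU}. Here a barrier obstructs the embedding itself.

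\begin{prop}\label{prop:key}
Suppose that $\bT(b)$ embeds into $M\setminus\Delta$, and that $b>\om(Z)$ for every basic class $Z$. Let $Z_1,\ldots,Z_N$ be basic classes, and put $A_0=0$ and $A_j=Z_1+\cdots+Z_j$. Assume that $A_N\cdot A_N>0$ and $\delta(A_N)>\om(A_N)$. Then for some $1\leq j\leq N$,
\begin{equation}\label{eq:key}
b\;\leq\;\om(A_j)-\delta(A_{j-1})-\delta(Z_j).
\end{equation}
\end{prop}

\begin{proof}
Put $m=\delta(A_N)$. Fix $\eps$ as in Theorem \ref{thm:counter}, so small that $(1-\eps)m>\om(A_N)$. By \eqref{eq:jump}, we can split $\{1,\ldots,m\}$ into blocks $B_1,\ldots,B_N$ with
\[
|B_j|=\delta(A_j)-\delta(A_{j-1})=A_j\cdot Z_j+1 .
\]
As $A_{j-1}\cdot Z_j\geq0$, we have $|B_j|\geq\delta(Z_j)$. Choose a subset $B_j'\subset B_j$ with $\delta(Z_j)$ elements.

\medskip\noindent
{\sc Step 1: The constraints.}
Fix $T$. We choose $J_T$-spheres $S_N,S_{N-1},\ldots,S_1$ in this order, together with paths of points. Suppose that the spheres $S_i$ with $i>j$ have been chosen, and let $Y_j$ be their union (so $Y_N=\emptyset$).

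For $a\in B_j'$ pick a point $p_a\in O_a\setminus Y_j$. Let $S_j$ be an embedded $J_T$-sphere in the class $Z_j$ through these $\delta(Z_j)$ points. It is not contained in $Y_j$, so it meets $Y_j$ in a finite set. For $a\in B_j\setminus B'_j$ pick points $p_a\in S_j\setminus Y_j$, in such a way that all the $p_a$ with $a\in B_j$ are distinct.

The points with $a\in B_j'$ never move. For $a\in B_j\setminus B_j'$, let $p_a(t)=p_a$ for $t\leq j-1$. During the interval $[j-1,j]$ let $p_a(t)$ travel inside the connected set $M\setminus Y_j$ to a point of $O_a$, and let it stay there for $t\geq j$.

\medskip\noindent
{\sc Step 2: Forced components.}
Let $t\in[j-1,j]$, and let $C\in\cC_{A_N}(J_T)$ pass through all the points $p_a(t)$. We claim that
\begin{equation}\label{eq:split}
C=C'+S_{j+1}+\cdots+S_N,
\end{equation}
where $C'\in\cC_{A_j}(J_T)$ passes through $p_a(t)$ for all $a\in B_1\cup\cdots\cup B_j$.

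Indeed, let $i>j$, and suppose that a cycle $C_i$ in the class $A_i$ passes through the points of the blocks $B_1,\ldots,B_i$. The points of $B_i$ have not moved yet, so $C_i$ contains $A_i\cdot Z_i+1$ distinct points of $S_i$. Hence $S_i$ is a component of $C_i$, and $C_{i-1}=C_i-S_i$ is a cycle in the class $A_{i-1}$. The points of the blocks $B_1,\ldots,B_{i-1}$ never lie on $S_i$, so they lie on $C_{i-1}$. The claim follows by descending induction from $C_N=C$.

At $t=0$ the same argument applies down to $i=1$, and gives $C=S_1+\cdots+S_N$.

\medskip\noindent
{\sc Step 3: Crossing the barrier.}
Apply Theorem \ref{thm:cont} to $J_T$, the class $A_N$ and our paths. Consider the continuous function $h$ on the resulting connected set $\cK$.

At $t=0$ we have $h(C)=\sum_i h(S_i)$, which tends to $0$ as $T\to\infty$ by Lemma \ref{lma:spheres}. At $t=N$ the cycle $C$ meets $O_1,\ldots,O_m$. Since $(1-\eps)m>\om(A_N)$, the disc property shows that $h(C)>1/2$ once $T$ is large.

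Hence for all large $T$ there is a point $(t,C)\in\cK$ with $h(C)=1/2$. Choose a sequence $T_\nu\to\infty$ along which $t$ lies in a fixed interval $[j-1,j]$, and split $C$ as in \eqref{eq:split}. By Lemma \ref{lma:spheres}, $h(C')\to1/2$. The cycle $C'$ meets $O_a$ for every $a\in B_1\cup\cdots\cup B_{j-1}\cup B_j'$. The barrier property now gives
\[
\om(A_j)\;\geq\; b+(1-\eps)\big(\delta(A_{j-1})+\delta(Z_j)\big).
\]
There are only finitely many values of $j$, so letting $\eps\to0$ proves \eqref{eq:key}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tube}}
(i) We may assume that $b>d$. Let $F$ and $G$ be the basic classes of $S^2(c)\times S^2(d)$, of areas $c$ and $d$. Write $(k,l)$ for $kF+lG$. Then
\[
\om(k,l)=kc+ld,\qquad \delta(k,l)=kl+k+l .
\]
If $A_j=(k,l)$, the right-hand side of \eqref{eq:key} equals
\begin{equation}\label{eq:steps}
ld+k(c-l-1)\ \text{ when }Z_j=F,\qquad kc+l(d-k-1)\ \text{ when }Z_j=G .
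\end{equation}

Take the sequence which consists of $n$ pairs $F,G$ followed by many copies of $F$. It ends at a class $(k,n)$, for which
\[
\delta(k,n)-\om(k,n)=k(n+1-c)-n(d-1).
\]
As $c<n+1$, this is positive for large $k$, and Proposition \ref{prop:key} applies.

Put $\mu(i)=i(c+d-i-1)$. For $i\leq n$ we have $\mu(i)-\mu(i-1)=c+d-2i\geq0$. By \eqref{eq:steps}, the right-hand side of \eqref{eq:key} takes the following values:
\begin{itemize}
\item $\mu(i)-(d-i)\leq\mu(n)$ at the class $(i,i-1)$, where $1\leq i\leq n$;
\item $\mu(i)\leq\mu(n)$ at the class $(i,i)$, where $1\leq i\leq n$;
\item $nd-k(n+1-c)\leq nd-n(n+1-c)=\mu(n)$ at the class $(k,n)$, where $k>n$.
\end{itemize}
Therefore $b\leq\mu(n)=n(c+d-n-1)$.

(ii) We may assume that $b>R$. Let every $Z_j$ be the class of a line in $\C P^2$. Then $\delta(A_j)=j(j+3)/2$, which exceeds $\om(A_j)=jR$ for large $j$. The right-hand side of \eqref{eq:key} is
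\[
jR-\frac{(j-1)(j+2)}2-2=\sum_{i=1}^j(R-i)-1\;\leq\;\Sigma(R)-1 .
\]
This finishes the proof. \qed

\section{Folding}\label{sec:fold}

We use the lifting map of symplectic folding \cite{LM1,Sch}. The new point is the arrangement of the lifts, which all take place in a single strip along the boundary of the moment image. Moving many layers in parallel is an idea also found in Hind's embeddings of ellipsoids \cite{Hind}.

\subsection{Ribbons}
Equip $\R^4$ with coordinates $(I,\theta,s,\varphi)$ and the form $dI\wedge d\theta+ds\wedge d\varphi$. Let $W$ be a surface with an immersion $(s,\varphi):W\to\R^2$ and the area form $ds\wedge d\varphi$. Let $u:W\to\R$ be a smooth function which locally depends only on $s$, and write $u'$ for its derivative in $s$. Define
\[
\Psi:(0,1)^2\times W\to\R^4,\qquad
\Psi(x,\theta,q)=\big(x+u(q),\;\theta,\;s(q),\;\varphi(q)-u'(q)\theta\big).
\]
Since $du=u'ds$ and $ds\wedge du'=0$, the map $\Psi$ pulls the symplectic form back to $dx\wedge d\theta+ds\wedge d\varphi$.

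Fix an integer $k\geq2$, a small number $\gamma>0$, and put $\tau=\gamma/(4k)$. Choose a smooth non-increasing function $f:\R\to[0,1]$ with $f=1$ on $(-\infty,0]$, $f=0$ on $[1+\gamma,\infty)$ and $|f'|\leq1$. Given lengths $\ell_1\geq\cdots\geq\ell_k>0$ and offsets $\alpha_1,\ldots,\alpha_{k-1}\in[0,4(k-1)\tau]$, we assemble $W$ from the following rectangles in the $(s,\varphi)$-plane, regarded as disjoint. For $1\leq i\leq k$ there is the \emph{row}
\[
\Pi_i=(0,\ell_i)\times(0,1),\qquad u=i-1 .
\]
For $1\leq i\leq k-1$ there is a \emph{hook}, made of three pieces:
\begin{align*}
\mathrm{out}_i&=[\ell_i,\ \ell_i+1+\gamma]\times(\alpha_i,\ \alpha_i+\tau), & u&=i-1,\\
\mathrm{turn}_i&=(\ell_i+1+\gamma,\ \ell_i+1+2\gamma)\times(\alpha_i,\ \alpha_i+3\tau), & u&=i-1,\\
\mathrm{in}_i&=[\ell_{i+1},\ \ell_i+1+\gamma]\times(\alpha_i+2\tau,\ \alpha_i+3\tau), & u&=i-1+f(s-\ell_i).
\end{align*}
Glue $\Pi_i$, $\mathrm{out}_i$, $\mathrm{turn}_i$, $\mathrm{in}_i$, $\Pi_{i+1}$, in this order, along their common vertical segments. The result is an open disc $W$ of area greater than $\ell_1+\cdots+\ell_k$, and $u$ is smooth on it.

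The map $\Psi$ is injective over each piece, and it preserves the coordinate $s$. To prove that it is injective, it therefore suffices to separate the pieces which are present at a given value of $s$. Note that $-1\leq u'\leq0$. So $\Psi$ never decreases $\varphi$, it preserves $\varphi$ wherever $u'=0$, and its image lies in $\{0<\varphi<1+\gamma\}$.

Suppose that $\Psi$ is injective, and that the coordinates $(I,s)$ of its image lie in the moment image of a polydisc or a ball $X$. Compose $\Psi$ with $(s,\varphi)\mapsto((1+\gamma)s,\varphi/(1+\gamma))$, and then with the action-angle map
\[
(I,\theta,s,\varphi)\mapsto\big(\sqrt{I/\pi}\,e^{2\pi i\theta},\ \sqrt{s/\pi}\,e^{2\pi i\varphi}\big).
\]
This embeds $(0,1)^2\times W$ into $(1+\gamma)X$. An open disc with an area form contains a copy of every closed disc of smaller area. Hence
\begin{equation}\label{eq:ribbon}
P(1-\gamma,\ \ell_1+\cdots+\ell_k)\ \text{ embeds into }\ (1+\gamma)X .
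\end{equation}

\subsection{Proof of Theorem \ref{thm:poly}}
For the upper bound, apply Theorem \ref{thm:tube}(i) to $\lambda P(c,d)$ and let $\lambda\downarrow1$. Here $\lfloor\lambda c\rfloor=n$ for $\lambda$ close to $1$, and
\[
n(c+d-n-1)=n(d-1)+n(c-n)\geq d,
\]
because $n,d\geq2$.

For the lower bound take $k=n$, $\ell_i=d-1$ and $\alpha_i=0$. For $s<d-1$ only the rows are present, and for $s>d+\gamma$ only the turns. In both cases different pieces are sent to disjoint ranges $i-1<I<i$.

For $d-1\leq s\leq d+\gamma$, the pieces $\mathrm{out}_i$ are sent to $\{\varphi<\tau\}$ and the pieces $\mathrm{in}_i$ to $\{\varphi>2\tau\}$. Within each of these two families the values of $u$ at a given $s$ differ by non-zero integers, so the ranges of $I$ are disjoint.

Thus $\Psi$ is injective. Its image lies in $\{0<I<n,\ 0<s<d+2\gamma\}$. Letting $\gamma\to0$ in \eqref{eq:ribbon}, we get $\beta(P(c,d))\geq\beta(P(n,d))\geq n(d-1)$. \qed

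\subsection{Proof of Theorem \ref{thm:ball}}
We have $\Sigma(7/2)-1=7/2$, and $\Sigma$ is continuous and increasing for $R\geq1$, with slope at least $3$ for $R>3$. So $\Sigma(R)-1\geq R$ for $R\geq7/2$, and the upper bound on $\beta$ follows from Theorem \ref{thm:tube}(ii).

For the lower bound take $k=\lfloor R\rfloor-1$ and
\[
\ell_i=R-1-i(1+2\gamma)\quad(0\leq i\leq k-1),\qquad \ell_k=\ell_{k-1},\qquad \alpha_i=4i\tau .
\]
The number $\ell_0$ is introduced for notation only. Note that $\ell_i+1+2\gamma=\ell_{i-1}$ for $1\leq i\leq k-1$.

We check injectivity. For $s<\ell_{k-1}$ only the rows are present. For $\ell_i\leq s<\ell_{i-1}$, where $1\leq i\leq k-1$, the pieces present are the following.
\begin{itemize}
\item The rows $\Pi_1,\ldots,\Pi_{i-1}$, which are sent to disjoint ranges in $\{I<i-1\}$.
\item For $i\geq2$, the part of $\mathrm{in}_{i-1}$ on which $u=i-1$. It is sent to $\{I>i-1,\ \varphi<\alpha_i\}$.
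\item The $i$-th hook, which is sent to $\{I>i-1,\ \varphi>\alpha_i\}$. Its pieces $\mathrm{out}_i$ and $\mathrm{in}_i$ are sent to $\{\varphi<\alpha_i+\tau\}$ and $\{\varphi>\alpha_i+2\tau\}$ respectively.
\end{itemize}
Hence $\Psi$ is injective.

Next we check that $I+s<R$ on the image. On $\Pi_i$ we have $I+s<i+\ell_i\leq R$. On $\mathrm{out}_i$ and $\mathrm{turn}_i$ we have $I+s<i+\ell_{i-1}\leq R$. On $\mathrm{in}_i$ we have $I+s<i+s+f(s-\ell_i)$. The last expression is non-decreasing in $s$, so it is at most $i+\ell_i+1+\gamma<R$.

Letting $\gamma\to0$ in \eqref{eq:ribbon} gives
\[
\beta(B(R))\;\geq\;\sum_{i=1}^{k-1}(R-1-i)+(R-k)\;=\;\Sigma(R)-R+2 .
\]

It remains to estimate $\rho(b)$. An elementary computation gives, for $R\geq1$,
\begin{equation}\label{eq:sigma}
\tfrac12R(R-1)\;\leq\;\Sigma(R)\;\leq\;\tfrac12\big(R-\tfrac12\big)^2 .
\end{equation}
Let $b\geq7/2$. If $P(1,b)$ embeds into $\Int B(R)$, then Theorem \ref{thm:tube}(ii) forces $R\geq7/2$ and $b+1\leq\Sigma(R)$. Hence $\rho(b)\geq\frac12+\sqrt{2b+2}$. Conversely, the number $R=\frac32+\sqrt{2b-7/4}$ satisfies $R\geq7/2$ and
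\[
b=\tfrac12R(R-1)-R+2\leq\beta(B(R)).
\]
Hence $\rho(b)\leq R<\frac32+\sqrt{2b}$. \qed

\subsection{Proof of Corollary \ref{cor:fill}}
After scaling, $P=P(1,b)$ with $b\geq1$.

Let $X=P(c,d)$ with $c\leq d$, so that $b=cd$. By non-squeezing, $c\geq1$. We have
\[
n(c+d-n-1)=nd-n(n+1-c)<cd .
\]
Theorem \ref{thm:tube}(i), applied to $\lambda X$ with $\lambda\downarrow1$, therefore gives $b\leq d$. Hence $c=1$ and $d=b$.

Let $X=B(R)$, so that $b=R^2/2$. By \eqref{eq:sigma} we have $\Sigma(R)-1<b$. Theorem \ref{thm:tube}(ii) then gives $b\leq R$, that is, $b\leq2$. But for $1\leq b\leq2$ it is known that $\rho(b)=b+1$ \cite{Hu}, and $b+1>\sqrt{2b}$. \qed

\section{Construction of the tools}\label{sec:constr}

\subsection{The model}
Let $(z,w)$ be the coordinates on $\C^2$, with area forms $\om_z$ and $\om_w$. Write $I=\pi|z|^2$, and let $\theta\in\R/\Z$ be the angle of $z$, so that $\om_z=dI\wedge d\theta$. For small $\eps\in(0,1/2)$, the given embedding of $\bT(b)$ is defined near
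\[
\big(\{1-\eps\leq I\leq1+3\eps\}\times D(b)\big)\;\cup\;\big(D(1+3\eps)\times D(\eps)\big).
\]
Choose a smooth function $r=r(I)$ with values in $(0,1]$, such that $r^2=\min\{1,\eps/b\}$ for $I\leq1-\eps$ and $r=1$ for $I\geq1$. By composing $(z,w)\mapsto(z,r(I)w)$ with the embedding, we identify
\[
Q=D(1+3\eps)\times D(b)
\]
with a subset of $M\setminus\Delta$. On $Q$ we have
\[
\om=\om_z+r^2\om_w+d(r^2)\wedge\lambda_w,\qquad \om^2=2r^2\,\om_z\wedge\om_w ,
\]
where $\lambda_w$ is the radial primitive of $\om_w$. The fibres $\{w=\mathrm{const}\}$ are symplectic. Their $\om$-orthogonal complements project isomorphically onto the $w$-plane, and on them $\om$ equals $r^2\om_w$.

We single out two disjoint parts of $Q$, the \emph{core} and the \emph{collar}:
\[
U=\{I<1-\eps\}\times\Int D(b),\qquad V=\{1+\eps\leq I\leq1+2\eps\}\times D(b).
\]

Let $j_T$ be an $\om_z$-compatible complex structure on $D(1+3\eps)$ which is standard for $I\leq1$, and whose metric on $\{1+\eps\leq I\leq1+2\eps\}$ is $T\,dI^2+T^{-1}d\theta^2$. Define $J_T$ on $Q$ to be $j_T$ on the fibres, and the lift of the standard complex structure of the $w$-plane on their complements. Then $J_T$ is compatible with $\om$, and the projection $w:Q\to D(b)$ is $J_T$-holomorphic. On $U$ the structure $J_T$ is the standard one. On $V$ both $J_T$ and $\om=\om_z+\om_w$ are products. Extend $J_T$ to an admissible structure on $M$. This is a mild form of neck stretching, which has been applied to polydiscs for instance in \cite{HL}. We shall not need any compactness theorem along the neck.

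Choose a smooth function $\chi=\chi(I)$ with values in $[0,1]$, such that $\chi=1$ for $I\leq1+\eps$, $\chi=0$ for $I\geq1+2\eps$, and $|\chi'|\leq2/\eps$. Choose a non-negative two-form $\sigma$, compactly supported in $\Int D(b)$, with $\int\sigma=1$. Put
\[
\Theta=\chi\cdot w^*\sigma ,
\]
extended by zero to $M$. Finally, let $O_a=\{I<1/2\}\times E_a$, where $E_1,E_2,\ldots$ are open discs whose closures are pairwise disjoint and lie in $\Int D(b)$.

\subsection{Proof of Theorem \ref{thm:counter}}
Positivity holds because $w$ is $J_T$-holomorphic.

Let $C\in\cC_A(J_T)$. On each local branch of $C$ in $Q$, the function $w$ is holomorphic. Discard the branches on which it is constant. For $y\in\Int D(b)$ define
\[
g_C(y)=\sum_{p\in C\cap Q,\ w(p)=y}\chi(p),
\]
where each point is counted with its multiplicity, a positive integer. By change of variables,
\[
\int g_C\,\xi=\int_{C\cap Q}\chi\,w^*\xi
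\]
for every two-form $\xi$ on $D(b)$. In particular, $g_C$ is integrable and $h(C)=\int g_C\,\sigma$.

\medskip\noindent
{\sc Step 1: The function $g_C$ is almost constant.}
Let $\alpha$ be a one-form with compact support in $\Int D(b)$. Then $\chi\,w^*\alpha$ extends by zero to a smooth form on $M$. Since $C$ is closed, Stokes' theorem gives
\[
\int g_C\,d\alpha=-\int_C d\chi\wedge w^*\alpha .
\]
The integrand is supported in the collar. There, in the metric defined by $\om$ and $J_T$, we have $|d\chi|\leq2/(\eps\sqrt T)$ and $|w^*\alpha|\leq\sup|\alpha|$. The area of $C$ in this metric is $\om(A)$. Hence the total variation of $g_C$ is at most $2\om(A)/(\eps\sqrt T)$.

By the Poincar\'e inequality on the disc, $g_C$ is $L^1$-close to its mean. The mean, in turn, is close to $\int g_C\,\sigma=h(C)$. Thus
\[
\|g_C-h(C)\|_{L^1(D(b))}\leq\frac{K\,\om(A)}{\sqrt T},
\]
where $K$ depends only on $b$, $\eps$ and $\sigma$.

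Now let $C_\nu$ be a sequence as in the theorem, and write $g_\nu=g_{C_\nu}$. We have shown that $g_\nu\to\eta$ in $L^1$.

\medskip\noindent
{\sc Step 2: Area in the core.}
Suppose that $\eta<1$. We have $\chi=1$ on $U$. So if a point of $U$ is counted in $g_\nu(y)$, then $g_\nu(y)\geq1$. It follows that
\begin{equation}\label{eq:flat}
\int_{C_\nu\cap U}w^*\om_w\;\leq\;\int_{\{g_\nu\geq1\}}g_\nu\,\om_w\;\leq\;\frac{\|g_\nu-\eta\|_{L^1}}{1-\eta}\;\longrightarrow\;0 .
\end{equation}

The cycles $C_\nu\cap U$ are effective divisors of bounded area in the bidisc $U$, with its standard complex structure. By Bishop's compactness theorem \cite{Bi}, a subsequence converges to an effective divisor $C_\infty$ in $U$. The convergence is in the sense of currents, and every limit in $U$ of points of the $C_\nu$ lies on $C_\infty$.

By \eqref{eq:flat}, $w$ is constant on each irreducible component of $C_\infty$. So each component is a full disc $\{I<1-\eps\}\times\{y\}$, of area $1-\eps$. The divisor $C_\infty$ meets the closures of $m$ of the sets $O_a$, and these closures have disjoint projections to the $w$-plane. Hence $C_\infty$ has at least $m$ components, and along the subsequence
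\begin{equation}\label{eq:core}
\liminf\int_{C_\nu\cap U}\om\;\geq\;(1-\eps)m .
\end{equation}
This proves the disc property.

\medskip\noindent
{\sc Step 3: Area in the collar.}
Suppose that $0<\eta<1$. Then the area of the set $\{0<g_\nu<1\}\subset D(b)$ tends to $b$. Over each point of this set lies a point of $C_\nu$ at which $0<\chi<1$, and such a point belongs to $V$. On $V$ we have $\om\geq w^*\om_w$ on complex lines. Therefore
\[
\liminf\int_{C_\nu\cap V}\om\;\geq\; b .
\]
Adding this to \eqref{eq:core} proves the barrier property. \qed

\subsection{Proof of Theorem \ref{thm:cont}}
We use the following form of the Gromov invariant of $M$; see \cite{Gr,Ta,McD}. For a generic almost complex structure and $\delta(A)$ generic points, there is a finite, odd number of connected embedded holomorphic curves in the class $A$ through the points. For a generic path of such data, these curves form a compact one-dimensional cobordism between the sets at the two ends.

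For the reader's convenience, we recall why this is elementary for our two manifolds. Consider a somewhere injective curve of genus $g$ in a class $B$ which passes through $q$ of the points. Its index is $2(c_1(B)+g-1-q)$. By adjunction this is at most $2(\delta(B)-q)$, with equality only for embedded curves. The index is even, so along a generic path it is non-negative. Hence $0\leq q\leq\delta(B)$, and $q=\delta(B)$ only if the curve is embedded.

In $M$, the conditions $\delta(B)\geq0$ and $\om(B)>0$ imply that $B$ is a sum of basic classes. Now $\delta(B+B')=\delta(B)+\delta(B')+B\cdot B'$ and $A\cdot A>0$. It follows that a reducible or non-reduced cycle in the class $A$ passes through fewer than $\delta(A)$ of the points. This gives compactness. The parity is computed for the standard complex structure, for which the curves in the class $A$ form a projective space of dimension $\delta(A)$.

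Now choose generic paths $(J^\nu_t,p_a^\nu(t))$, $t\in[0,N]$, such that $J^\nu_t\to J$ in $C^\infty$ and $p_a^\nu(t)\to p_a(t)$, uniformly in $t$. Each cobordism has an odd number of boundary points over $t=0$. It therefore contains an arc which joins $t=0$ to $t=N$.

Regard these arcs as compact connected subsets of $[0,N]\times\mathcal{D}$, where $\mathcal{D}$ is the space of two-dimensional currents on $M$ whose mass is at most a suitable constant. In the weak topology $\mathcal{D}$ is compact and metrizable. A subsequence of the arcs thus converges in the Hausdorff metric to a compact set $\cK$. This set is connected, and it contains points with $t=0$ and with $t=N$.

Every $(t,C)\in\cK$ is a limit of pairs $(t_\nu,C_\nu)$, where $C_\nu$ is an embedded $J_{t_\nu}^\nu$-holomorphic curve in the class $A$ through the points $p_a^\nu(t_\nu)$. The genus of $C_\nu$ is fixed by adjunction. By Gromov compactness, $C$ is a $J$-cycle in the class $A$ which passes through the points $p_a(t)$. \qed

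\section{Further directions}\label{sec:further}

\subsection{The remaining gap}
In the proof of Proposition \ref{prop:key}, the $j$-th stage moves $|B_j|-\delta(Z_j)$ points into the tube. We allow for the worst case, in which the barrier is crossed before any of them arrives. For $P(n,d)$ with $n$ an integer this loses nothing. For the ball our two bounds differ by $R-3$.

\begin{qtn}
Is $\beta(B(R))=\Sigma(R)-R+2$ for all $R\geq3$? What is $\beta(P(c,d))$ for non-integer $c>2$?
\end{qtn}

\subsection{From tubes to single tori}
Polterovich and Shelukhin \cite{PS} found displaceable Lagrangian tori in $S^2\times S^2$ which admit only finitely many disjoint Hamiltonian images. For related packing questions see \cite{HK,Fa,BCC}. Theorem \ref{thm:tube} is a packing constraint for a continuous configuration of tori. The continuity is essential to our proof, since it forces a sheet to cover the whole disc $D(b)$ at once. A family of curves can cross finitely many separate tori one at a time, and the barriers then need not add up.

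\begin{qtn}
Does Theorem \ref{thm:tube} have a discrete version? Specifically, suppose that a Hamiltonian diffeomorphism of $\C^2$ takes all the tori $\partial D(1)\times\partial D(i)$, $i=1,\ldots,N$, into $B(R)$. Is $N$ bounded in terms of $R$?
\end{qtn}

\begin{thebibliography}{99}

\bibitem{Bi} E. Bishop, \emph{Conditions for the analyticity of certain sets}, Michigan Math. J. 11 (1964).

\bibitem{BCC} J. Brendel, J.-P. Chass\'e, L. C\^ot\'e, \emph{A note on the cardinality of Lagrangian packings}, arXiv:2604.20628.

\bibitem{CH} L. Caporaso, J. Harris, \emph{Counting plane curves of any genus}, Invent. Math. 131 (1998).

\bibitem{CN} K. Christianson, J. Nelson, \emph{Symplectic embeddings of four-dimensional polydisks into balls}, Algebr. Geom. Topol. 18 (2018).

\bibitem{CG} D. Cristofaro-Gardiner, \emph{Symplectic embeddings from concave toric domains into convex ones}, J. Differential Geom. 112 (2019).

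\bibitem{CFS} D. Cristofaro-Gardiner, D. Frenkel, F. Schlenk, \emph{Symplectic embeddings of four-dimensional ellipsoids into integral polydiscs}, Algebr. Geom. Topol. 17 (2017).

\bibitem{CGHMSS} D. Cristofaro-Gardiner, V. Humili\`ere, C. Y. Mak, S. Seyfaddini, I. Smith, \emph{Quantitative Heegaard Floer cohomology and the Calabi invariant}, Forum Math. Pi 10 (2022).

\bibitem{Fa} S. Faisal, \emph{Packing integral Lagrangian tori}, arXiv:2612.00357.

\bibitem{FHW} A. Floer, H. Hofer, K. Wysocki, \emph{Applications of symplectic homology I}, Math. Z. 217 (1994).

\bibitem{Gr} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

\bibitem{Guth} L. Guth, \emph{Symplectic embeddings of polydisks}, Invent. Math. 172 (2008).

\bibitem{GU} J. Gutt, M. Usher, \emph{Symplectically knotted codimension-zero embeddings of domains in $\R^4$}, Duke Math. J. 168 (2019).

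\bibitem{Hind} R. Hind, \emph{Some optimal embeddings of symplectic ellipsoids}, J. Topol. 8 (2015).

\bibitem{HK} R. Hind, E. Kerman, \emph{Packing Lagrangian tori}, Geom. Topol. 28 (2024).

\bibitem{HL} R. Hind, S. Lisi, \emph{Symplectic embeddings of polydisks}, Selecta Math. 21 (2015).

\bibitem{HO} R. Hind, E. Opshtein, \emph{Squeezing Lagrangian tori in dimension 4}, Comment. Math. Helv. 95 (2020).

\bibitem{Hu} M. Hutchings, \emph{Beyond ECH capacities}, Geom. Topol. 20 (2016).

\bibitem{LM1} F. Lalonde, D. McDuff, \emph{The geometry of symplectic energy}, Ann. of Math. 141 (1995).

\bibitem{LM2} F. Lalonde, D. McDuff, \emph{Hofer's $L^\infty$-geometry: energy and stability of Hamiltonian flows, II}, Invent. Math. 122 (1995).

\bibitem{McD} D. McDuff, \emph{Lectures on Gromov invariants for symplectic 4-manifolds}, in: Gauge Theory and Symplectic Geometry, Kluwer, 1997.

\bibitem{MSa} D. McDuff, D. Salamon, \emph{$J$-holomorphic Curves and Symplectic Topology}, 2nd ed., Amer. Math. Soc., 2012.

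\bibitem{MS} D. McDuff, F. Schlenk, \emph{The embedding capacity of 4-dimensional symplectic ellipsoids}, Ann. of Math. 175 (2012).

\bibitem{PS} L. Polterovich, E. Shelukhin, \emph{Lagrangian configurations and Hamiltonian maps}, Compos. Math. 159 (2023); arXiv:2102.06118.

\bibitem{Sch} F. Schlenk, \emph{Embedding Problems in Symplectic Geometry}, de Gruyter, 2005.

\bibitem{Ta} C. H. Taubes, \emph{Counting pseudo-holomorphic submanifolds in dimension 4}, J. Differential Geom. 44 (1996).

\end{thebibliography}

\end{document}
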